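\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{An abelian variety with endomorphism ring $\Zz$ all of whose reductions split}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the function field analogue of the Murty--Patankar conjecture is false in every positive characteristic: there is an abelian variety of dimension $7$ over a global function field, with geometric endomorphism ring $\Zz$, which has no simple reduction. The example comes from a general result. If $A$ is an abelian variety in characteristic $p$ and the slopes of $H^{2r+1}(A)$ are at least $r$, then $H^{2r+1}(A)(r)$ is, after a finite extension, the first cohomology of an abelian variety.
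\end{abstract}

\maketitle

\section{Introduction}

Our aim is to construct an abelian variety over a global function field which has no endomorphisms other than the integers, and which nevertheless splits modulo every place. Over a number field, Murty and Patankar~\cite{mp} conjectured that an absolutely simple abelian variety with commutative geometric endomorphism ring has, after a finite extension, absolutely simple reduction at a set of places of density one. Cases of this were proved by Chavdarov~\cite{chav} and Achter~\cite{achter}, and Zywina~\cite{zywina} deduced it from the Mumford--Tate conjecture. The same question arises over function fields, where Chavdarov obtained a positive answer when the monodromy is the full symplectic group. We show that in general the answer over function fields is negative.

\begin{theorem}\label{th-1}
Let $p$ be a prime. There exist a global function field $K$ of characteristic $p$ and abelian varieties $A$ and $B$ over $K$, of dimensions $3$ and $7$ and with good reduction everywhere, such that:

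\emph{(1)} $\End(B_{\bar K})=\Zz$; in particular $B$ is absolutely simple.

\emph{(2)} For every place $v$ of $K$, the reduction $B_v$ is isogenous to $A_v\times C_v$ for some abelian variety $C_v$ of dimension $4$.

\emph{(3)} For a set of places of density one, $A_v$ and $C_v$ are absolutely simple.
\end{theorem}

The number of distinct simple factors can be made as large as one wishes; see Proposition~\ref{pr-many}.

The mechanism is as follows. The eigenvalues of a Frobenius element are the values of the weights of the monodromy representation, and the Galois group of its characteristic polynomial is typically the Weyl group. The simple factors of a typical reduction should therefore correspond to the Weyl orbits of weights. The primitive part of $\ext^3$ of the standard representation of $Sp(6)$ has dimension $14$, and its weights form two orbits, of sizes $6$ and $8$. The problem is to realize this representation as a Tate module. In characteristic $0$ this is impossible, since Pink~\cite{pink} proved that only minuscule representations occur. In characteristic $p$ we prove that, for exterior powers, the only obstruction comes from the slopes.

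\begin{theorem}\label{th-2}
Let $A$ be an abelian variety of dimension $g$ over a field $K$ of characteristic $p$, with slopes $s_1\leq\cdots\leq s_{2g}$. Let $k=2r+1\leq 2g$, with $r\geq 0$, and assume that
\begin{equation}\label{eq-slopes}
s_1+\cdots+s_k\geq r.
\end{equation}
Then there exist a finite extension $K'/K$, an abelian variety $B$ over $K'$, and isomorphisms of Galois modules
$$
V_\ell(B)\simeq (\ext^k V_\ell(A))(-r)\qquad\text{for all primes }\ell\neq p.
$$
\end{theorem}

Dually, $H^k(A_{\bar K},\Qq_\ell)(r)\simeq H^1(B_{\bar K},\Qq_\ell)$, so $B$ plays the role of an intermediate Jacobian. If $K$ is finitely generated, then~(\ref{eq-slopes}) is also necessary, because the Frobenius eigenvalues of the reductions of $B$ are algebraic integers. A statement of this kind is suggested by Grothendieck's generalized Tate conjecture~\cite[\S 10]{brauer}, and over finite fields it is essentially a consequence of Honda--Tate theory. We do not prove that the isomorphism is induced by an algebraic cycle.

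The closest earlier work is that of B\"ultel~\cite{bultel}. By a deformation argument, he constructed families of abelian varieties in positive characteristic whose monodromy representation \emph{contains} a prescribed representation of a semisimple group. Katz's exponential sums with monodromy $G_2$~\cite[Ch.~9]{esde} also give non-minuscule pieces of Tate modules. Those constructions make use of extra endomorphisms, and we know of no earlier non-minuscule example with endomorphism ring $\Zz$.

The idea of deforming an abelian scheme away from an ample curve by Serre--Tate theory, and then algebraizing, is taken from Krishnamoorthy and P\'al~\cite{kp}, who apply it to local systems of rank two. Here we choose the curve inside the supersingular locus, where the required abelian scheme can be built by linear algebra over $\Qq$.

\begin{remark}
Theorem~\ref{th-1} has no bearing on the original conjecture over number fields. It does show that two theorems over number fields fail over function fields. One is Serre's theorem~\cite{serre} that an abelian variety of odd dimension with geometric endomorphism ring $\Zz$ has full symplectic monodromy: that of $B$ is $Sp(6)$, not $Sp(14)$. The other is the theorem of Khare and Larsen~\cite{kl} that two abelian varieties have a common geometric isogeny factor if their reductions have one at a set of places of density one.
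\end{remark}

\textbf{Notation.} We write $\End^0=\End\otimes\Qq$, and $A^t$, $G^t$ for the duals of an abelian scheme and of a $p$-divisible group. The slopes of $A$ are those of $H^1_{\mathrm{crys}}(A_{\bar K})$, counted with multiplicity. A set of places of a function field has density one if its proportion among the places of degree $N$ tends to $1$ as $N\to\infty$. We fix an integer $n\geq 3$ prime to $p$, and denote by $\mathcal A_g$ the moduli space of principally polarized abelian varieties of dimension $g$ in characteristic $p$ with symplectic level $n$ structure.

\section{Realization of exterior powers as Tate modules}

Let $\Omega$ be an algebraically closed field of characteristic $p$, let $X$ be a smooth variety over $\Omega$ (possibly a point), and let $A$ be an abelian scheme over $X$. We use two realizations of $A$, and write $H(A)$ for either of them.

The first is $V(A)=T(A)\otimes\Qq$, where $T(A)=\prod_{\ell\neq p}T_\ell(A)$. The second is the $F$-isocrystal $M(A)[1/p]$. Here $M(A)=M(A[p^\infty])$, and $M(G)$ is the covariant Dieudonn\'e crystal of a $p$-divisible group $G$, that is, the contravariant crystal of $G^t$. By de Jong~\cite[Main Theorem~1]{dj}, $M$ is an equivalence from $p$-divisible groups over $X$ to finite locally free $F$-crystals on which $pF^{-1}$ is integral.

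Let $\one(1)$ be the Tate object; in the crystalline case its Frobenius is $p$. Put
$$
\Lambda(H)=(\ext^kH)(-r),\qquad k=2r+1.
$$
We identify $\ext^kH$ with the image of the antisymmetrizing projector of $H^{\otimes k}$. A polarization of $A$ gives a perfect alternating pairing $\psi\colon H\otimes H\to\one(1)$ on $H=H(A)$. Since $k-2r=1$, the restriction of $\psi^{\otimes k}$ is a perfect pairing
$$
\psi_k\colon\Lambda(H)\otimes\Lambda(H)\to\one(1).
$$

We begin with the supersingular case. The important point is that a single abelian variety works for both realizations, functorially.

\begin{lemma}\label{lm-ss}
Let $(A,\lambda)$ be a polarized supersingular abelian variety over $\Omega$. There exist an abelian variety up to isogeny $B(A)$, a $\Qq$-polarization $\mu$ of $B(A)$, and for both realizations an isomorphism
$$
\iota\colon H(B(A))\to\Lambda(H(A))
$$
carrying the pairing of $\mu$ to $\psi_k$. A quasi-isogeny $u\colon A\to A'$ preserving the polarizations induces a quasi-isogeny $B(A)\to B(A')$ whose realizations are $\Lambda(H(u))$.

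If $(A,\lambda)$ and all endomorphisms of $A$ are defined over a subfield, then so is $B(A)$, and the \'etale isomorphism $\iota$ is Galois equivariant.
\end{lemma}

\begin{proof}
The algebra $R=\End^0(A)$ is central simple over $\Qq$ of dimension $(2\dim A)^2$. Hence $R\otimes\one\simeq\End(H)$ for $H=H(A)$. (In the adelic case, recall that $\End(A)\otimes\Zz_\ell\to\End(T_\ell(A))$ has torsion-free cokernel.) Sending $v\otimes w$ to the endomorphism $y\mapsto\psi(w,y)v$ identifies $(H\otimes H)(-1)$ with $\End(H)$. Grouping the last $2r$ factors in pairs, we get
$$
H^{\otimes k}(-r)\simeq H\otimes_\Qq R^{\otimes r}=H(B_1),\qquad B_1=A\otimes_\Qq R^{\otimes r},
$$
where $B_1$ is, up to isogeny, a power of $A$.

Let $\dagger$ be the Rosati involution, and let $a\in R$. The action of $a$ on the first factor of $H^{\otimes k}$ is its action on $A$. Its action on the factor $2j$ is left multiplication by $a$ on the $j$-th copy of $R$, and its action on the factor $2j+1$ is right multiplication by $a^\dagger$ on that copy. Thus the action of $R^{\otimes k}$ comes from a homomorphism $R^{\otimes k}\to\End^0(B_1)$ which does not depend on the realization.

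The Goldman element of $R\otimes R$ acts on $H\otimes H$ by exchanging the factors~\cite[\S 3.A]{kmrt}. So one idempotent $\eps\in\End^0(B_1)$ acts as the antisymmetrizing projector in both realizations. Let $B(A)$ be its image.

The pairing $\psi^{\otimes 2}$ on $(H\otimes H)(-1)$ corresponds to the form $\tau(a,b)=\Trd(ab^\dagger)$ on $R$, which is positive definite. Hence $\psi^{\otimes k}$ is the pairing of the $\Qq$-polarization $\lambda\otimes\tau^{\otimes r}$ of $B_1$, and we let $\mu$ be its restriction to $B(A)$. The remaining assertions follow by transport of structure.
\end{proof}

The next lemma connects any abelian variety with the supersingular locus. Parts (1) and (2) are proved in Appendix~A, and part (3) in Appendix~B.

\begin{lemma}\label{lm-surface}
Let $A_0$ be an abelian variety of dimension $g\geq 2$ over $\Omega$ which satisfies~\emph{(\ref{eq-slopes})} and is not supersingular. There exist a smooth connected projective surface $S$, a surjective morphism $f\colon S\to\Pp^2$, a line $L\subset\Pp^2$, an open set $S^\circ\subset S$, and a principally polarized abelian scheme $(A,\lambda)$ over $S^\circ$ with level $n$ structure, such that:

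\emph{(1)} $Z=f^{-1}(L)_{\mathrm{red}}$ is a divisor with strict normal crossings contained in $S^\circ$, and the fibres of $A$ over $Z$ are supersingular.

\emph{(2)} The fibre $A_x$ is isogenous to $A_0$ for some $x\in S^\circ(\Omega)$.

\emph{(3)} There is a $p$-divisible group $G$ over $S^\circ$ with $M(G)[1/p]\simeq\Lambda(M(A)[1/p])$.
\end{lemma}

We also need a result of Hironaka and Matsumura~\cite[Th.~2.7 and Th.~3.3]{hm}:
\begin{quote}
(HM) Let $Y\to\Pp^2$ be a surjective morphism from an integral projective surface, and let $\hat Y$ be the completion of $Y$ along the inverse image of a line. Then every formal rational function on $\hat Y$ comes from a rational function on $Y$. In particular, that inverse image is connected.
\end{quote}

The main step is the following.

\begin{proposition}\label{pr-main}
In the situation of Lemma~\ref{lm-surface}, there exist an open set $U$ with $Z\subset U\subset S^\circ$, an abelian scheme $B$ over $U$, and an isomorphism
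$$
\theta\colon V(B)\to\Lambda(V(A))|_U .
$$
For $z\in Z(\Omega)$, the map $\theta_z$ is the composite of $\iota$ with the realization of a quasi-isogeny $B_z\to B(A_z)$.
\end{proposition}

\begin{proof}
The pairing $\psi_k$ defines a quasi-isogeny $\nu\colon G\to G^t$. Let $\mathcal T=(\ext^kT(A))(-r)$, which is a lattice in $\Lambda(V(A))$. Choose an integer $c\geq 1$ such that $c\nu$ is an isogeny and $c\psi_k$ is integral on $\mathcal T$. The sheaf $\mathcal T/n\mathcal T$ is constant, and we fix a trivialization of it.

\emph{Step 1: the components of $Z$.} Let $C$ be an irreducible component of $Z$, and let $z_0\in C(\Omega)$. Supersingular abelian varieties of the same dimension are geometrically isogenous~\cite[Th.~4.2]{oort74}. Homomorphisms between abelian varieties whose $n$-torsion is rational are defined over the base field~\cite{silverberg}, and they extend over a smooth curve. So there is a quasi-isogeny
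$$
u\colon A_{z_0}\times C\to A|_C .
$$
We may assume that $u$ is the identity at $z_0$. By rigidity it then preserves the polarizations.

The maps $\Lambda(H(u))\circ\iota$ identify the realizations of $B(A_{z_0})\times C$ with $\Lambda(H(A))|_C$. By de Jong's theorem, the crystalline identification comes from a quasi-isogeny of $p$-divisible groups $B(A_{z_0})[p^\infty]\times C\to G|_C$. Dividing a suitable representative of $B(A_{z_0})\times C$ by a finite flat subgroup, we obtain an abelian scheme $B_C$ over $C$ with identifications
\begin{equation}\label{eq-ident}
B_C[p^\infty]=G|_C,\qquad T(B_C)=\mathcal T|_C .
\end{equation}
The $\Qq$-polarization $c\mu$ of $B_C$ induces $c\nu$ and $c\psi_k$. It is therefore integral at all primes, so it is a polarization. The trivialization of $\mathcal T/n\mathcal T$ gives a level $n$ structure on $B_C$.

\emph{Step 2: gluing.} Let $z\in C(\Omega)$. Lemma~\ref{lm-ss}, applied to $u_z$, gives a quasi-isogeny $(B_C)_z\to B(A_z)$ under which the identifications~(\ref{eq-ident}) correspond to $\iota$. If $z$ also lies on another component $C'$, we deduce a quasi-isogeny $(B_C)_z\to(B_{C'})_z$ inducing the identity on $G_z$ and on $\mathcal T_z$. This is an isomorphism, and it respects the polarizations and the level structures.

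Let $\mathcal M$ be the moduli scheme over $\Omega$ of polarized abelian varieties with level $n$ structure, of the dimension and polarization degree at hand. It is a fine moduli scheme, and it is quasi-projective~\cite[Ch.~7]{git}. The classifying maps $C\to\mathcal M$ agree at the nodes of $Z$, so they define a morphism $Z\to\mathcal M$, and hence an abelian scheme $B_Z$. The objects classified by $\mathcal M$ have no nontrivial automorphisms, so the gluing maps of $B_Z$ are the isomorphisms just constructed. Therefore the identifications~(\ref{eq-ident}) glue as well:
\begin{equation}\label{eq-glued}
B_Z[p^\infty]=G|_Z,\qquad T(B_Z)=\mathcal T|_Z .
\end{equation}

\emph{Step 3: deformation.} Let $Z_m$ be the $m$-th infinitesimal neighbourhood of $Z$ in $S$. By the Serre--Tate theorem~\cite[Th.~1.2.1]{katz}, deforming an abelian scheme, or a homomorphism, over a nilpotent thickening in characteristic $p$ is equivalent to deforming the corresponding $p$-divisible group, or homomorphism. Hence $G|_{Z_m}$ and $c\nu$ define compatible deformations of $B_Z$ and of its polarization to all the $Z_m$. The level structure lifts uniquely. We get a morphism
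$$
\hat\varphi\colon\hat S\to\mathcal M\subset\Pp^N,
$$
where $\hat S$ is the completion of $S$ along $Z$.

\emph{Step 4: algebraization.} The formal scheme $\hat S$ is regular and connected, so the ratios of the nonzero homogeneous coordinates of $\hat\varphi$ are formal rational functions. By (HM) they are rational functions on $S$, and they define a rational map $\varphi$ from $S$ to $\Pp^N$.

Let $z\in Z$, and take as denominator a coordinate which does not vanish at $z$. The ratios then lie in $\Omega(S)\cap\hat{\mathcal O}_{S,z}=\mathcal O_{S,z}$. So $\varphi$ is a morphism near $Z$, with completion $\hat\varphi$. It satisfies the equations of the closure of $\mathcal M$, because $\hat\varphi$ does. It therefore maps an open neighbourhood $U\subset S^\circ$ of $Z$ into $\mathcal M$. This gives an abelian scheme $B$ over $U$ extending $B_Z$.

\emph{Step 5: the Tate module.} Let $U'\to U$ be a connected finite \'etale cover. Applying (HM) to the normalization of $S$ in $U'$, we see that the inverse image of $Z$ in $U'$ is connected. Thus $\pi_1(Z)\to\pi_1(U)$ is surjective, and the second identification in~(\ref{eq-glued}) extends to $U$. This defines $\theta$. The description of $\theta_z$ was obtained in Step~2.
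\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-2}]
Denote the given abelian variety by $A_0$, and take $\Omega=\bar K$. If $g=1$, then $k=1$ and there is nothing to prove. If $A_0$ is supersingular, we apply Lemma~\ref{lm-ss}.

Otherwise, we apply Lemma~\ref{lm-surface} and Proposition~\ref{pr-main}, and choose $z\in Z(\Omega)$. There is a finite extension $K'/K$ over which the following are defined: the schemes $S^\circ$, $U$, $(A,\lambda)$ and $B$; the points $x$ and $z$; the isogeny between $A_x$ and $A_0$; all endomorphisms of $A_z$; and the quasi-isogeny $B_z\to B(A_z)$. Then $\theta_z$ is Galois equivariant. The group $\pi_1(U_{K'},z)$ is generated by $\pi_1(U_\Omega,z)$ and the image of the section defined by $z$, so $\theta$ descends to $U_{K'}$.

The point $x$ need not lie in $U$, but the sheaf $\mathcal V=\Lambda(V(A))$ is lisse on all of $S^\circ_{K'}$. Choose an integral curve $D\subset S^\circ_{K'}$ which passes through $x$ and is regular there. The Tate module of the generic fibre of $B$ is unramified along $D$. By the N\'eron--Ogg--Shafarevich criterion~\cite[\S 7.4, Th.~5]{blr}, this fibre has good reduction at the generic point of $D$, and the rational Tate module of the reduction is the restriction of $\mathcal V$. A second application of the criterion, to $\mathcal O_{D,x}$, gives an abelian variety over $K'$ with rational Tate module $\mathcal V_x\simeq\Lambda(V(A_0))$.
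\end{proof}

\begin{remark}
Each $B_C$ is isogenous to a constant abelian scheme. All of the geometric monodromy of $B$ therefore comes from the cycles in the dual graph of $Z$. This is why the functoriality in Lemma~\ref{lm-ss} is needed.
\end{remark}

\section{Construction of the example}

We need an abelian variety which satisfies~(\ref{eq-slopes}) and has large monodromy.

\begin{lemma}\label{lm-family}
Let $g=2r+1\geq 3$. There is a principally polarized abelian variety $A$ of dimension $g$ over a global function field of characteristic $p$, with good reduction everywhere and slopes $r/g$ and $(r+1)/g$, whose geometric monodromy group maps onto $\prod_{\ell\nmid np}Sp(2g,\Zz_\ell)$.
\end{lemma}

\begin{proof}
Let $Y\subset\mathcal A_g\otimes\bar\Ff_p$ be the closed Newton stratum attached to these slopes, each with multiplicity $g$. It is projective, because its points have $p$-rank $0$~\cite[Th.~1.1]{oort74}. It contains the supersingular locus, so its dimension is at least $\lfloor g^2/4\rfloor\geq 2$.

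Chai and Oort proved that a Newton stratum which is not supersingular is irreducible at every level prime to $p$ (see~\cite[Th.~3.1]{co} and~\cite{chai}). Hence the fundamental group of the normalization $\tilde Y$ of $Y$ maps onto $\prod_{\ell\nmid np}Sp(2g,\Zz_\ell)$.

Let $C\subset\tilde Y$ be a curve which is a general complete intersection of very ample divisors. It is smooth, projective and connected, and it meets the open Newton stratum. A connected finite \'etale cover of $\tilde Y$ is irreducible and projective, so the inverse image of $C$ in it is connected, by Bertini's connectedness theorem. Thus $\pi_1(C)\to\pi_1(\tilde Y)$ is surjective. The curve $C$ and its map to $\mathcal A_g$ are defined over a finite field, and we let $A$ be the generic fibre of the resulting abelian scheme.
\end{proof}

After a finite extension of the base field, the geometric monodromy is still open in this product. Let $v$ be a place of such an extension, with residue field of order $q$. We write the Frobenius eigenvalues of $A_v$ as
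$$
\alpha_1^+,\alpha_1^-,\ldots,\alpha_g^+,\alpha_g^-,\qquad \alpha_i^+\alpha_i^-=q .
$$
We call $v$ \emph{generic} if these numbers are distinct and the Galois group of the field they generate is the whole Weyl group $W=\{\pm1\}^g\rtimes\mathfrak S_g$ of $Sp(2g)$. Chavdarov~\cite{chav} proved that the generic places have density one whenever the geometric monodromy modulo $\ell$ is $Sp(2g,\Ff_\ell)$ for all large $\ell$; see also~\cite{kowalski}. This applies here.

For odd $j\leq g$, define
$$
P_j=\prod_{|I|=j}\ \prod_{\delta\in\{\pm\}^I}(T-\gamma_{I,\delta})\in\Qq[T],
\qquad
\gamma_{I,\delta}=q^{(1-j)/2}\prod_{i\in I}\alpha_i^{\delta_i},
$$
where $I$ runs over subsets of $\{1,\ldots,g\}$. Thus $P_1$ is the characteristic polynomial of Frobenius for $A_v$.

\begin{lemma}\label{lm-orbits}
Let $v$ be generic and $m\geq 1$. Then the numbers $\gamma_{I,\delta}^m$ are pairwise distinct, and those with $|I|=j$ form a single Galois orbit.
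\end{lemma}

\begin{proof}
The second assertion holds because $W$ is transitive on the pairs $(I,\delta)$ with $|I|=j$.

For the first, let $\beta_i=\alpha_i^+/\alpha_i^-$. The multiplicative relations between the $\beta_i$ span a $W$-stable subspace of the irreducible representation $\Qq^g$. If this subspace were nonzero, all the $\beta_i$ would be roots of unity. Since $(\alpha_i^+)^2=q\beta_i$, the eigenvalues would generate an abelian extension of $\Qq$, which is not the case. So the $\beta_i$ are multiplicatively independent, and we conclude from the formula $\gamma_{I,\delta}^2=q\prod_{i\in I}\beta_i^{\delta_i}$, where the signs $\delta_i$ are read as $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-1}]
Take $A$ as in Lemma~\ref{lm-family} with $g=3$. Its slopes are $1/3$ and $2/3$, so~(\ref{eq-slopes}) holds for $k=3$. By Theorem~\ref{th-2}, over a finite extension $K$ of the base field there is an abelian variety $B'$ with
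$$
V_\ell(B')\simeq(\ext^3V_\ell(A))(-1)=V_\ell(A)\oplus E .
$$
Here we fix $\ell\nmid np$, and $E$ is the primitive part, of dimension $14$. It is an absolutely irreducible representation of $Sp(6)$, and hence of every open subgroup of the Galois group of $K$.

Tate's conjecture for homomorphisms of abelian varieties holds over $K$, by Zarhin and Mori (see~\cite[Ch.~XII]{mb}). So there is a homomorphism $A\to B'$ with finite kernel. Its cokernel $B$ has dimension $7$ and satisfies $V_\ell(B)\simeq E$. It has good reduction everywhere, because $E$ is unramified. The irreducibility of $E$ gives $\End(B_{\bar K})\otimes\Qq_\ell=\Qq_\ell$, which is (1).

At any place $v$, the characteristic polynomial of Frobenius on $(\ext^3V_\ell(A))(-1)$ is $P_1^2P_3$. That of $B_v$ is therefore $P_1P_3$. Since it is divisible by $P_1$, Tate's theorem~\cite[Th.~1]{tate} shows that $A_v$ is an isogeny factor of $B_v$. This is (2), and $C_v$ has characteristic polynomial $P_3$.

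If $v$ is generic, Lemma~\ref{lm-orbits} shows that every power of Frobenius has irreducible characteristic polynomial on $A_v$ and on $C_v$. This gives (3).
\end{proof}

\section{Arbitrarily many factors}

Higher exterior powers give reductions which split further.

\begin{proposition}\label{pr-many}
Let $p$ be a prime and $r\geq 1$. There is an abelian variety $B$ over a global function field $K$ of characteristic $p$, with good reduction everywhere and $\End(B_{\bar K})=\Zz$, such that no reduction $B_v$ is simple and, for a set of places of density one, $B_v$ has exactly $r+1$ isogeny classes of geometrically simple factors.
\end{proposition}

\begin{proof}
Take $A$ as in Lemma~\ref{lm-family} with $g=2r+1$. Condition~(\ref{eq-slopes}) holds for $k=g$. It also holds for $k=g-2$, since $(g-2)r/g\geq r-1$. So over a finite extension $K$ there are abelian varieties $B'$ and $B''$ with rational Tate modules $(\ext^gV_\ell(A))(-r)$ and $(\ext^{g-2}V_\ell(A))(1-r)$.

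The first module is the direct sum of the second and of its primitive part $E$, which is absolutely irreducible under $Sp(2g)$ and does not occur in the second. As before, there is a homomorphism $B''\to B'$ with finite kernel. Its cokernel $B$ satisfies $V_\ell(B)\simeq E$, has good reduction everywhere, and has geometric endomorphism ring $\Zz$.

A weight with $g-2t$ nonzero coordinates has multiplicity $\binom{2t}{t}$ in $\ext^g$ and $\binom{2t}{t-1}$ in $\ext^{g-2}$. The characteristic polynomial of Frobenius for $B_v$ is therefore
$$
\prod_{t=0}^rP_{g-2t}^{\,c_t},\qquad c_t=\binom{2t}{t}-\binom{2t}{t-1}\geq 1 .
$$
It has $P_1$ as a proper divisor, so $A_v$ is a proper isogeny factor of $B_v$ for all $v$. If $v$ is generic, then by Lemma~\ref{lm-orbits} the characteristic polynomial of each power of Frobenius has exactly $r+1$ distinct irreducible factors. By~\cite{tate}, these correspond to the isogeny classes of simple factors.
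\end{proof}

\section*{Appendix A: surfaces through a given point}

We prove parts (1) and (2) of Lemma~\ref{lm-surface}. Let $\mathcal A_g^*$ be the minimal compactification of $\mathcal A_g$ over $\Omega$, and let $\omega$ be its ample Hodge bundle. The Ekedahl--Oort stratification partitions $\mathcal A_g$ according to the isomorphism class of the $p$-torsion, and it extends to $\mathcal A_g^*$. We use three facts about it.

\begin{itemize}
\item[(a)] There are finitely many strata. They are locally closed and equidimensional, and the closure of a stratum is a union of strata. For $g\geq 2$, the strata of dimension at most $1$ lie in $\mathcal A_g$ and are supersingular (Oort~\cite{oort01}).

\item[(b)] For each stratum $Y$, some positive power of $\omega$ has a section on the reduced closure $\bar Y\subset\mathcal A_g^*$ whose non-vanishing locus is exactly $Y$. These are the generalized Hasse invariants of Goldring--Koskivirta~\cite[\S I.2]{gk} and Boxer~\cite{boxer}.

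\item[(c)] Each isogeny class of $p$-divisible groups over an algebraically closed field contains a minimal group, which is determined up to isomorphism by its $p$-torsion (Oort~\cite{oort05}). Every abelian variety over $\Omega$ is isogenous to a principally polarized one whose $p$-divisible group is minimal~\cite[\S\S 3, 5]{oort04}.
\end{itemize}

By (c), there is a point $x_0\in\mathcal A_g(\Omega)$, isogenous to $A_0$, whose stratum $Y_0$ has constant Newton polygon on $Y_0\cap\mathcal A_g$. Let $X=\bar Y_0$ and $d=\dim X$. Since $A_0$ is not supersingular, (a) gives $d\geq 2$. Let $X_i$ be the union of the strata of dimension at most $i$ contained in $X$, viewed as a reduced closed subscheme.

Let $Y\subset X$ be a stratum of dimension $i$. Its Hasse invariant vanishes at every point where $\bar Y$ meets the closed set $X_i\setminus Y$. So a power of it extends by zero to $X_i$. Adding such extensions, taken of the same degree, over all $Y$ of dimension $i$, we get a section on $X_i$ with zero set $X_{i-1}$. By ampleness, a power of this section extends to a section $h_i$ on $X$.

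We may assume that $h_0,\ldots,h_d$ are sections of the same power of $\omega$. By descending induction,
$$
\{h_i=\cdots=h_d=0\}=X_{i-1},\qquad X_{-1}=\emptyset .
$$
Hence $h=(h_0:\cdots:h_d)$ is a morphism $X\to\Pp^d$. It is finite, because $\omega$ is ample. The inverse image of the line $L=\{h_2=\cdots=h_d=0\}$ is $X_1$, which is supersingular.

Choose a plane $\Pi\subset\Pp^d$ containing $L$ and $h(x_0)$, and let $S_0$ be an irreducible component of $h^{-1}(\Pi)$ through $x_0$. Its dimension is at least $2$ by Krull's theorem, and at most $2$ by finiteness. So $S_0\to\Pi\simeq\Pp^2$ is surjective. The generic point of $S_0$ lies in $Y_0\cap\mathcal A_g$, because this set is open in $X$ and contains $x_0$.

Now let $S\to S_0$ be any surjection from a smooth connected projective surface on which the inverse image of $L$ has strict normal crossings. Let $S^\circ$ be the inverse image of $\mathcal A_g$, let $A$ be the pull-back of the universal abelian scheme, and let $x$ be a point above $x_0$. Then (1) and (2) hold, and the generic fibre of $A$ has the same slopes as $A_0$.

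\section*{Appendix B: the $p$-divisible group}

We show that $S\to S_0$ can be chosen so that part (3) of Lemma~\ref{lm-surface} holds. The lattice $\ext^kM(A)$ need not be stable under $p^{-r}\ext^kF$, so we replace it by one built from a chain of isogenies.

Let $\Omega'$ be an algebraic closure of the function field of $S_0$, and let $W'$ be its ring of Witt vectors. By the Dieudonn\'e--Manin classification, $M(A_{\Omega'})[1/p]$ is a direct sum of isocrystals with bases $y,Fy,\ldots,F^{b-1}y$, where $F^by=p^ay$. Give $F^iy$ the weight $ia/b$. This yields a basis $x_1,\ldots,x_{2g}$ with weights $w_1/e,\ldots,w_{2g}/e$, where $e\geq 1$ and the $w_j$ are integers. For $i\in\Zz$, put
$$
\rho\Bigl(\sum_j c_jx_j\Bigr)=\min_j(\ord_pc_j+w_j/e),\qquad
M_i=\{\rho\geq i/e\}=\bigoplus_jp^{\lceil(i-w_j)/e\rceil}W'x_j .
$$
On a summand of slope $s$, the map $F$ increases $\rho$ by exactly $s$. So each $M_i$ is stable under $F$ and $pF^{-1}$, and $M_{i+e}=pM_i$.

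After dividing the basis by a power of $p$, we may assume that $M(A_{\Omega'})\subset M_e$. Then $M_i=M(A_{\Omega'}/H_i)$ for $0\leq i\leq e$, where $H_0\supset\cdots\supset H_e$ are finite subgroup schemes of some $A_{\Omega'}[p^m]$, and $H_0=p^{-1}H_e$.

These subgroups are defined over a finite extension of the function field of $S_0$. They give a point, over that extension, of a product of Grassmannians of quotients of $\mathcal O_{A[p^m]}$. Take the closure of this point, compactify it over $S_0$, and resolve singularities. We obtain a surface $S$ as in Appendix~A such that the $H_i$ extend to finite flat closed subschemes of $A$ over $S^\circ$. By flatness they are subgroup schemes, and they satisfy the same relations. Put $\mathcal M_i=M(A/H_i)\subset M(A)[1/p]$, and extend this chain to all $i\in\Zz$ by the rule $\mathcal M_{i+e}=p\mathcal M_i$. Define
$$
N=\sum_{i_1+\cdots+i_k=0}\mathcal M_{i_1}\wedge\cdots\wedge\mathcal M_{i_k}\ \subset\ \ext^kM(A)[1/p].
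$$
By periodicity, this sum has only finitely many distinct terms.

We first check that $N$ is a finite locally free crystal. Let $\Spec R\subset S^\circ$ be a small affine open set, let $\tilde R$ be a $p$-adically complete smooth lift of $R$ with a lift of Frobenius, and evaluate the crystals on $\tilde R$. The quotient $\mathcal M_i/\mathcal M_{i+1}$ is killed by $p$ and has projective dimension at most $1$ over the regular ring $\tilde R$. By the Auslander--Buchsbaum formula, it is projective over $R$. So, locally, $\mathcal M_0$ has a basis $y_j$ adapted to the chain: there are integers $u_j$ with
$$
\mathcal M_i=\bigoplus_jp^{\lceil(i-u_j)/e\rceil}\tilde Ry_j\qquad\text{for all } i.
$$
For a subset $J$ of cardinality $k$, put $y_J=\bigwedge_{j\in J}y_j$ and $u_J=\sum_{j\in J}u_j$. Then
\begin{equation}\label{eq-N}
N=\bigoplus_Jp^{\lceil-u_J/e\rceil}\tilde Ry_J,
\end{equation}
so $N$ is locally free. As the image of a finite direct sum of tensor products of the $\mathcal M_i$, it inherits their quasi-nilpotent connections and their gluing isomorphisms. Hence it is a crystal.

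It remains to show that $\Phi=p^{-r}\ext^kF$ and $p\Phi^{-1}$ are integral on $N$. The Frobenius-equivariant map $\tilde R\to W'$ is injective modulo $p$, so this can be checked over $W'$. By~(\ref{eq-N}), the formation of $N$ commutes with this base change. The same formula, applied to the basis $x_j$, gives $N\otimes W'=\{\rho\geq 0\}$, where $\rho$ is extended to $\ext^k$ by giving $x_J$ the weight $w_J/e$.

The map $\Phi$ permutes the lines spanned by the $x_J$. On the line of $x_J$ it increases $\rho$ by $s_J-r$, where $s_J$ is the sum of the slopes of the $x_j$ for $j\in J$. By~(\ref{eq-slopes}) we have $s_J\geq r$. The slopes are symmetric under $s\mapsto 1-s$, so also $s_J\leq k-r=r+1$. Thus neither $\Phi$ nor $p\Phi^{-1}$ decreases $\rho$, and both are integral on $N$. By de Jong's theorem, $(N,\Phi)=M(G)$ for a $p$-divisible group $G$ over $S^\circ$. This completes the proof of Lemma~\ref{lm-surface}.

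\end{document}
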